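\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Problem}{Problem}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Vr}{V_{\mathrm{reg}}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Painlev\'e systems for simple gauge groups with matter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a simple group $G$ and a representation $N$ we attach an explicit non-autonomous Hamiltonian system of order $2\operatorname{rank}G$, which generalizes $P_{III}$ and $P_V$. Under three conditions on the weights of $N$, we prove that it has the Painlev\'e property for all values of the masses. This covers every asymptotically free theory with exceptional gauge group and full hypermultiplets, as well as $Spin_{14}$ with a spinor. The proof uses no Lax pair.
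\end{abstract}

\section{Introduction}

The Painlev\'e equations $P_{III}$ and $P_V$ are known to govern the four-dimensional $\mathcal N=2$ gauge theories with group $SL_2$ and at most three doublets (see \cite{GIL,BLMST}). The time is the instanton counting parameter, and the parameters of the equations are the masses. One is thus led to the following problem.

\begin{Problem}\label{prob}
Let $G$ be a simple group and $N$ a representation defining an asymptotically free theory. Find the corresponding Hamiltonian system of order $2\operatorname{rank}G$, and prove that it has the Painlev\'e property.
\end{Problem}

For $N=0$ the system is a non-autonomous Toda chain, as shown by Bonelli, Globlek and Tanzini \cite{BGT}. They propose to treat theories of class $\mathcal S$ by isomonodromic deformations, for which the Painlev\'e property is a theorem of Miwa and Malgrange \cite{Mi,Ma}. That approach needs a Lax pair. As far as we know, no such system has been written down for an exceptional group with matter in the asymptotically free range. For $Spin_{14}$ with a spinor, even the autonomous problem of finding the Seiberg--Witten solution is listed as unsolved in \cite[\S3.5.4]{BT}.

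In this paper we solve Problem \ref{prob} for all exceptional groups, and for the classical groups under two conditions on $N$. The system is
\begin{equation}\label{sys}
t\frac{dq}{dt}=\frac{\partial H}{\partial p},\qquad t\frac{dp}{dt}=-\frac{\partial H}{\partial q},
\end{equation}
with the Hamiltonian
\begin{equation}\label{ham}
H=\frac12(p,p)+tM,\qquad M=\sum_{\beta\ \mathrm{long\ root}}c_\beta(p)\bigl(e^{(\beta,q)}-1\bigr),
\end{equation}
$$
c_\beta(p)=\frac{\prod_{\mu:\,(\mu,\beta)=1}\bigl((\mu,p)+m_\mu\bigr)}{(\beta,p)^2\prod_{\gamma:\,(\gamma,\beta)=1}(\gamma,p)}.
$$
Here $p,q$ lie in the Cartan subalgebra, $\mu$ runs over the weights of $N$, $\gamma$ runs over the roots, and $m_\mu$ is the mass of the irreducible summand containing $\mu$. The function $M$ is the monopole operator of smallest charge, in the abelianized description of the Coulomb branch due to \cite{BDG,BFN}.

We first show that \eqref{sys} remains holomorphic in certain canonical charts. This point of view comes from Takano and his collaborators \cite{MMT}, and in higher dimension from Sasano \cite{Sa}. We then continue a family of series solutions through one pole and find that it is periodic in its exponents. For $P_{VI}$, such series and their continuation go back to Jimbo \cite{J} and Guzzetti \cite{Gu}. The new point is that periodicity and the maximum principle force the radius of meromorphy to be infinite. We therefore never have to classify the movable singularities.

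The results are stated in Section 2. The charts are treated in Section 3, the series in Section 4, and their continuation in Section 5. The theorems are proved in Section 6.

\section{Main results}

Let $G$ be a simply connected simple complex group, with root system $\Phi$, Weyl group $W$ and dual Coxeter number $h^\vee$. We identify the Cartan subalgebra $V=V_\R\otimes\C$ with its dual so that the long roots have square length $2$. Let $S$ be the set of long roots. It generates the coroot lattice $Q$. Let $\Vr$ be the complement of the root hyperplanes.

Put $T=\operatorname{Hom}(Q,\C^*)$, and define $u\in T$ by $u^\lambda=e^{(\lambda,q)}$. For $c\in\C^*$ and a weight $\xi$, we write $c^{[\xi]}\in T$ for the element $\lambda\mapsto c^{(\lambda,\xi)}$. Weights of $N$ are counted with multiplicity. We assume that

\smallskip
$(A1)$ $|(\mu,\beta)|\le1$ for every weight $\mu$ of $N$ and every $\beta\in S$.

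$(A2)$ $b:=2h^\vee-\#\{\mu:(\mu,\theta)=1\}>0$, where $\theta\in S$.

$(A3)$ For orthogonal $\theta,\beta\in S$, the number of weights with $(\mu,\theta)(\mu,\beta)<0$ is at most the number of roots with this property.
\smallskip

\noindent
Given $(A1)$, the number $b$ is the beta coefficient, and $(A2)$ is asymptotic freedom.

\begin{Theorem}\label{th1}
Let the masses be arbitrary, and let $(p(t),u(t))\in\Vr\times T$ be a local solution of \eqref{sys}. For every $F\in\C[V\times T]^W$, the function $F(p(t),u(t))$ extends to a meromorphic function of $\log t$ on $\C$.
\end{Theorem}

Thus \eqref{sys} has the Painlev\'e property on $(V\times T)/W$. The following pairs satisfy $(A1)$. The last two columns are obtained by counting weights.
\begin{center}\small
\begin{tabular}{|c|c|c|c|}\hline
$G$&$N$&$b$&$(A3)$\\ \hline
$G_2$&$i\cdot\mathbf 7$&$8-2i$&empty\\ \hline
$F_4$&$i\cdot\mathbf{26}$&$18-6i$&$2i\le10$\\ \hline
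$E_6$&$i\cdot\mathbf{27}$&$24-6i$&$2i\le12$\\ \hline
$E_7$&$i\cdot\mathbf{56}$&$36-12i$&$4i\le16$\\ \hline
$E_8$&$0$&$60$&holds\\ \hline
$SL_n,\ n\ge4$&$i\cdot\C^n\oplus j\cdot\Lambda^2$&$2n-i-(n-2)j$&$j\le2$\\ \hline
$Sp_{2n},\ n\ge2$&$i\cdot\C^{2n}\oplus j\cdot\Lambda^2_0$&$2n+2-i-(2n-2)j$&$j\le1$\\ \hline
$Spin_n,\ n\ge9$&$i\cdot\C^n\oplus\Sigma$&$2n-4-2i-\frac14\dim\Sigma$&$i\le n-4,\ \dim\Sigma\le64$\\ \hline
\end{tabular}
\end{center}
Here $\Sigma$ is a sum of (half-)spin representations, and any summand may be replaced by its dual. For an exceptional group, every asymptotically free $N$ occurs in this list (see \cite[Table 2]{BT}), and $(A3)$ follows from $(A2)$.

Next we describe the charts. Consider the affine functions $\ell(p)=(\mu_\ell,p)+m_\ell$ of two kinds. They are $(\mu,p)+m_\mu$ for the nonzero weights of $N$, with sign $e_\ell=1$, and $(\gamma,p)$ for the roots, with sign $e_\ell=-1$. With $y_+=\max(y,0)$, we have
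\begin{equation}\label{deg}
c_\beta=\prod_\ell\ell^{\,e_\ell(\mu_\ell,\beta)_+},\qquad \deg c_\beta=\frac12\sum_\ell e_\ell|(\mu_\ell,\beta)|=2-b.
\end{equation}
For $\theta\in S$ put
$$
\kappa_\theta(p)=\prod_{(\mu_\ell,\theta)>0}\ell(p)^{[e_\ell\mu_\ell]}\in T.
$$

\begin{Proposition}\label{charts}
For $t\ne0$, the system \eqref{sys} is holomorphic in each of the following coordinate systems.

{\rm(I)} For $\theta\in S$: the coordinates $p$ and $\tilde u=\kappa_\theta(p)u$, on $\Vr\times T$.

{\rm(II)} For $\gamma\in\Phi$, with $g=(\gamma,p)$: the $s_\gamma$-invariant coordinates
$$
\hat p=p+\frac{g\,u^{-\gamma^\vee}}{1-u^{-\gamma^\vee}}\,\gamma^\vee,\qquad
\hat u=\Bigl(\frac{1-u^{-\gamma^\vee}}{g}\Bigr)^{[\gamma]}u,
$$
wherever $p$ lies on no root hyperplane other than $g=0$.

{\rm(III)} For $\theta\in S$, with $p=p'+x\theta$ and $(\theta,p')=0$: the coordinates $p'$ and
$$
\zeta=\frac1{x+1/2},\qquad E=\zeta^{-2}+t\tilde u^\theta,\qquad \check u=\zeta^{[\theta]}\tilde u,
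$$
subject to $t\check u^\theta=E\zeta^2-1$. Here $\zeta$ is near $0$, and $(\gamma,p')\ne0$ for all roots $\gamma\perp\theta$.
\end{Proposition}

\begin{Remark}\rm
Let $G=SL_2$ with three doublets. In the chart (II), put $\frac12(\gamma,\hat p)=XY-m_1$ and $\hat u^{-\gamma}=Y(XY+m_2-m_1)$. Up to a function of $t$, we get
$$
H=X(X-1)Y(Y+t)-2m_1XY+(m_1-m_2)Y+(m_3-m_1)tX,
$$
which is the Hamiltonian of $P_V$.
\end{Remark}

We shall deduce Theorem \ref{th1} from a statement about series solutions. Let $\sigma\in V$ and $v\in T$. Define the vector field $\cL$ by $\cL\sigma=0$ and $\cL(t^nv^\nu)=(n+(\nu,\sigma))t^nv^\nu$. The substitution
$$
p=\sigma+P,\qquad u^\lambda=v^\lambda e^{(\lambda,Y)}
$$
sends the orbits of $\cL$ to solutions of \eqref{sys} exactly when
\begin{equation}\label{conj}
\begin{aligned}
\cL P&=-\sum_{\beta\in S}c_\beta(\sigma+P)\,e^{(\beta,Y)}tv^\beta\,\beta,\\
\cL Y&=P+\sum_{\beta\in S}\nabla c_\beta(\sigma+P)\bigl(e^{(\beta,Y)}tv^\beta-t\bigr).
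\end{aligned}
\end{equation}
Call $\sigma$ \emph{irrational} if $(\nu,\sigma)\notin\mathbb Q$ for all nonzero $\nu\in Q$. For such $\sigma$, induction on $n$ gives a unique formal solution
$$
Z=(P,Y)=\sum_{n\ge1}\sum_\nu Z_{n,\nu}(\sigma)\,t^nv^\nu.
$$
Its coefficients are rational in $\sigma$, and $\nu$ runs over the sums of at most $n$ long roots. We denote the resulting series $(p,u)$ by $\Psi(\sigma,v,t)$. It is $W$-equivariant.

\begin{Theorem}\label{th2}
Assume that the masses are nonzero. There is a locally finite union of hyperplanes in $V$, with complement $V'$, having the following property. For every $F\in\C[V\times T]^W$, the series $F\circ\Psi$ converges near $V'\times T\times\{0\}$ and extends meromorphically to $V'\times T\times\C$. For every $\theta\in S$, the extension is invariant under
\begin{equation}\label{tau}
\tau_\theta:(\sigma,v,t)\longmapsto
\Bigl(\sigma+\theta,\ \frac{\kappa_\theta(\sigma)}{\kappa_{-\theta}(\sigma+\theta)}\Bigl(\frac t{a^2}\Bigr)^{[\theta]}v,\ t\Bigr),
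\end{equation}
where $a=1+(\theta,\sigma)$.
\end{Theorem}

\begin{Remark}\rm
We do not treat the conformal case $b=0$ or half-hypermultiplets. Some asymptotically free representations of classical groups violate $(A1)$ or $(A3)$, such as $\mathrm{Sym}^2\C^n$ and $\Lambda^3\C^8$. For these we leave Problem \ref{prob} open. The invariance under \eqref{tau} is what a Fourier series formula as in \cite{GIL} would predict, but we do not identify a tau function with an instanton partition function.
\end{Remark}

\section{Proof of Proposition \ref{charts}}

(I) The transformation adds the gradient of a function of $p$ to $q$, so it is canonical. We have $c_\beta u^\beta=\tilde c_\beta\tilde u^\beta$, where
\begin{equation}\label{ctilde}
\tilde c_\beta=\prod_{(\mu_\ell,\theta)>0}\ell^{\,e_\ell(-\mu_\ell,\beta)_+}\prod_{(\mu_\ell,\theta)\le0}\ell^{\,e_\ell(\mu_\ell,\beta)_+}.
\end{equation}
These functions are holomorphic on $\Vr$, and $\tilde c_\theta=1$. Hence
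\begin{equation}\label{split}
H=H_\theta+tK,\qquad H_\theta=\frac12(p,p)+t\tilde u^\theta,\qquad K=\sum_{\beta\ne\theta}\tilde c_\beta\tilde u^\beta-\sum_\beta c_\beta.
\end{equation}

(II) Put $\eta=(\gamma^\vee,q)/2$, which is conjugate to $g$. The transformation keeps the components $p^\perp,q^\perp$ orthogonal to $\gamma$. It replaces $(\eta,g)$ by
$$
\hat\eta=\log\frac{2\sinh\eta}{g},\qquad \hat g=g\coth\eta,
$$
and $\{\hat\eta,\hat g\}=\coth^2\eta-\sinh^{-2}\eta=1$. Its inverse is given by
$$
g^2=\hat g^2-4\hat u^{-\gamma^\vee},\qquad u=\Bigl(\frac{\hat g+g}2\Bigr)^{[\gamma]}\hat u,
$$
and $s_\gamma$ acts by $g\mapsto-g$. If $(\gamma,\beta)=0$, then $c_\beta$ is $s_\gamma$-invariant and regular along $g=0$, and $u^\beta=\hat u^\beta$. If $(\gamma,\beta)=1$, write $c_\beta=f/g$. Then
$$
c_\beta u^\beta+c_{s_\gamma\beta}u^{s_\gamma\beta}=\hat u^\beta\,\frac{f(p)(\hat g+g)-f(s_\gamma p)(\hat g-g)}{2g}.
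$$
This expression and $c_\beta+c_{s_\gamma\beta}$ are even in $g$ and regular at $g=0$. If $\gamma$ is long, write $c_\gamma=f/g^2$. Since $u^\gamma-1=\hat u^\gamma g(\hat g+g)/2$, the terms $\beta=\pm\gamma$ of $M$ add up to the right-hand side above with $\beta=\gamma$. So $H$ is a holomorphic function of $\hat p$, $\hat u^{-\gamma^\vee}$, $t$ and the $t\hat u^\beta$.

(III) By \eqref{ctilde}, the degree of $\tilde c_\beta$ in $x$ is
$$
d_\beta=\sum_{(\mu_\ell,\theta)(\mu_\ell,\beta)<0}e_\ell\,|(\mu_\ell,\beta)|.
$$
We claim that $d_\beta+(\beta,\theta)\le0$ for $\beta\ne\theta$.
\begin{itemize}
\item If $(\beta,\theta)=1$, then $\theta-\beta\in S$. Every $\mu_\ell$ in the sum has $|(\mu_\ell,\theta-\beta)|\ge2$. By $(A1)$, only the roots $\pm(\theta-\beta)$ occur, so $d_\beta=-2$.
\item If $(\beta,\theta)=0$, the claim is $(A3)$.
\item If $(\beta,\theta)=-1$, then $\theta+\beta\in S$. Add the degree formulas \eqref{deg} for $\theta$ and $\beta$, and subtract the one for $\theta+\beta$. This gives $\sum e_\ell\min(|(\mu_\ell,\theta)|,|(\mu_\ell,\beta)|)=2-b$, summed over the same $\ell$ as $d_\beta$. The two sums differ only at the roots $\pm\beta$. Hence $d_\beta=-b$.
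\item If $\beta=-\theta$, then $d_\beta=4-2b\le2$.
\end{itemize}
Thus $\tilde c_\beta\tilde u^\beta$ is $\check u^\beta$ times a holomorphic function of $(\zeta,p')$.

Next expand $\sum_\beta c_\beta=\sum_jB_j(p')x^j$ at $x=\infty$. For $\beta\perp\theta$, the symmetry under $s_\theta$ and $s_\beta$ shows that $c_\beta$ has degree $d_\beta\le0$ in $x$. So only the other $\beta$ contribute to $B_j$ for $j\ge1$. Such a $B_j$ has at most simple poles, and they lie along the hyperplanes of the roots orthogonal to $\theta$. It is invariant under the reflections in these roots, so it is a polynomial. Its degree is at most $2-b-j$, whence $B_j=0$ for $j\ge2$. The symmetry under $s_\theta$ gives $B_1=0$. Therefore $K$ is holomorphic in $(\zeta,p',\check u)$.

With a dot for $t\,d/dt$, the system of $H_\theta$ is
$$
\dot\zeta=E\zeta^2-1,\quad \dot E=0,\quad \dot p'=0,\quad
\dot{\check u}^\lambda=\bigl((\lambda,p')+(\lambda,\theta)(E\zeta-\tfrac12)\bigr)\check u^\lambda.
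$$
The nonzero Poisson brackets of the coordinates are
\begin{gather*}
\{\zeta,E\}=E\zeta^2-1,\qquad \{\check u^\lambda,E\}=(\lambda,\theta)E\zeta\,\check u^\lambda,\\
\{\check u^\lambda,\zeta\}=-\tfrac12(\lambda,\theta)\zeta^2\check u^\lambda,\qquad
\{\check u^\lambda,p'\}=\bigl(\lambda-\tfrac12(\lambda,\theta)\theta\bigr)\check u^\lambda.
\end{gather*}
They are holomorphic, and hence so is the vector field of $tK$. \qed

\section{Convergence of the series solutions}

We use three classical extension theorems. The first two hold because meromorphic functions extend to the envelope of holomorphy (see \cite{KS,Si}). The third is due to Rothstein \cite{R}. For $C\subset V_\R\times\R$, put
$$
D(C)=\{(v,t)\in T\times\C^*:(\log|v|,\log|t|)\in C\}.
$$

$(E1)$ Let $U$ be a polydisc and $C$ a connected open set. A meromorphic function on $U\times D(C)$ extends meromorphically to $U\times D(\operatorname{conv}C)$.

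$(E2)$ Let $B$ be a complex manifold, and let $f$ be meromorphic near $B\times\{0\}\subset B\times\C$. Let $R(y)$ be the supremum of the $R$ such that $f$ extends meromorphically to a neighbourhood of $\{y\}\times\{|t|<R\}$. Then $-\log R$ is plurisubharmonic, the constant $-\infty$ being allowed. We call $R$ the \emph{radius} of $f$.

$(E3)$ If $f$ is holomorphic near $B\times\{0\}$ and every $f(y,\cdot)$ extends meromorphically to $\C$, then $f$ extends meromorphically to $B\times\C$.

\begin{Lemma}\label{ode}
Let $c>0$. Let $\mathcal F(\rho,Z)$ be continuous for $\rho\le0$, $\|Z\|\le1$, and holomorphic in $Z$ and in some parameters. Suppose that it is $\frac c2$-Lipschitz in $Z$ and that $\|\mathcal F(\rho,0)\|\le\frac c2e^{c\rho}$. Then $dZ/d\rho=\mathcal F$ has exactly one solution with $\|Z\|\le e^{c\rho}$, and this solution is holomorphic in the parameters.
\end{Lemma}

\begin{proof}
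The map $Z\mapsto\int_{-\infty}^\rho\mathcal F$ preserves the unit ball for the norm $\sup e^{-c\rho}\|Z\|$, and contracts it by the factor $\frac12$.
\end{proof}

We always take $\|(P,Y)\|=|P|/\delta+|Y|$ with $\delta$ small. The term $P$ in the equation for $Y$ then contributes only $\delta$ to the Lipschitz constant.

Let $\cD$ be the set of points of $\Vr$ near which the $Z_{n,\nu}$ are holomorphic and bounded by $\mathrm{const}^n$. Near such a point, $\Psi$ converges on a region
\begin{equation}\label{cone}
|tv^\beta|<\epsilon\qquad(\beta\in S).
\end{equation}
Put $\Pi=\{x\in V_\R:|(\beta,x)|<1\text{ for all }\beta\in S\}$. The hyperplanes $(\gamma,\sigma)=n$, with $\gamma\in\Phi$ and $n\in\Z$, are called \emph{walls}.

\begin{Lemma}\label{conv}
{\rm(i)} If $\sigma\in\Vr$ and $\Re\sigma+\R\Im\sigma$ meets $\Pi$, then $\sigma\in\cD$. In particular, $\cD+Q$ contains the complement of the walls.

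{\rm(ii)} Let $\sigma\in\Vr$ and $\Re\sigma\in\Pi$. Suppose that a solution of \eqref{conj} along an orbit $e^{r\cL}(\sigma,v,t)$ decays exponentially as $r\to-\infty$ in $\R$. Then it is given by $\Psi$ for $r\ll0$.
\end{Lemma}

\begin{proof}
(i) By assumption, there is an $\omega$ with $|\omega|=1$ such that $\Re\omega$ and all $\Re\bigl(\omega(1+(\beta,\sigma))\bigr)$ exceed some $c>0$. Along $e^{\rho\omega\cL}$, the quantities $t$ and $tv^\beta$ decay at least like $e^{c\rho}$ as $\rho\to-\infty$. So Lemma \ref{ode} applies to \eqref{conj} along these rays, on the region \eqref{cone} with $\epsilon$ small. The value at $\rho=0$ is holomorphic in $(\sigma,v,t)$ and vanishes at $t=0$. By uniqueness it solves \eqref{conj}. Its Laurent series is $Z$ for irrational $\sigma$, and Cauchy's inequalities give the required bounds.

If $\sigma$ lies on no wall, then some $x\in\Re\sigma+\R\Im\sigma$ lies on no wall. For the point $\nu\in Q$ nearest to $x$, we have $x-\nu\in\Pi$.

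(ii) This is the uniqueness in Lemma \ref{ode}, with $\omega=1$ and $c$ small.
\end{proof}

\section{Continuation through a pole}

From now on the masses are nonzero. Consider the $\sigma$ such that some $\ell(\sigma)$ vanishes, or such that a line $\sigma+\C\theta$, $\theta\in S$, meets the intersection of two distinct hyperplanes $\ell=0$. They lie in finitely many hyperplanes with rational normal vectors. Remove from $V$ the images of these hyperplanes under $W\ltimes Q$, and all the walls. This defines $V'$.

Fix $\theta\in S$. Choose a regular $\xi\in Q$ in a chamber for which $\theta$ is the highest root, and put $k=(\theta,\xi)$. We make the change of variables
\begin{equation}\label{scale}
t=\ve^k,\qquad v=\ve^{[-\xi]}w.
\end{equation}
Then $tv^\theta=w^\theta$, while $t$ and all the other $tv^\beta$ are divisible by $\ve$.

Put $a=1+(\theta,\sigma)$ and $z=-c_\theta(\sigma)\,tv^\theta/a^2$, so that $\cL z=az$. Differentiation shows that
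\begin{equation}\label{liou}
p=\sigma+\frac{az}{1-z}\,\theta,\qquad \tilde u=(1-z)^{[-\theta]}\kappa_\theta(\sigma)\,v
\end{equation}
sends the orbits of $\cL$ to solutions of the system of $H_\theta$. Here $t\tilde u^\theta=-a^2z/(1-z)^2$.

\begin{Proposition}\label{neck}
Let $U$ be a polydisc with closure in $V'\cap\cD$, and let $A\subset V_\R$ be a sufficiently large ball about $0$. Then $U+\theta\subset\cD$. For some $\ve_0>0$, there is a meromorphic function on
$$
\sigma\in U,\qquad \log|w|\in A,\qquad |\ve|<\ve_0
$$
which equals $F\circ\Psi$ where $|z|$ is small and $F\circ\Psi\circ\tau_\theta$ where $|z|$ is large.
\end{Proposition}

\begin{proof}
\emph{Step 1.} Take the charts (I) and (III) for $\theta$, and the charts (II) for the roots with $(\gamma,\theta)>0$. Rescale $u,\tilde u,\hat u,\check u$ in the same way as $v$, and take $\ve$ as a further coordinate. The roots in question have $(\gamma,\xi)>0$, so $u^{-\gamma^\vee}$ and $\hat u^{-\gamma^\vee}$ become divisible by $\ve$. By the formulas of Section 3, the system, together with $\dot\ve=\ve/k$, is holomorphic at $\ve=0$ in every chart. At $\ve=0$ it is the system of $H_\theta$.

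At $\ve=0$ the chart (II) reduces to $\hat p=p$, $\hat u=g^{[-\gamma]}u$. Near a point of $g=0$ lying on no other hyperplane $\ell=0$, this differs from (I) by a unit. So the charts glue to a germ $\mathcal X$ of complex manifold along $\{\ve=0\}$, which carries a holomorphic vector field. We denote its flow by $\phi$. The function $F$ is rational in every chart, so it is meromorphic on $\mathcal X$.

For $\sigma\in V'$, the formula \eqref{liou} defines a point of $\{\ve=0\}\subset\mathcal X$ for every $w\in T$. Indeed, $p$ moves on the line $\sigma+\C\theta$. It crosses the root hyperplanes inside the charts (II), and $z=1$ corresponds to $\zeta=0$, $E=a^2/4$. For small $z$, \eqref{liou} is the restriction of $\Psi$ to $\ve=0$, by uniqueness of the formal solution.

Choose a real $\rho$ so large that $e^{-\rho}z$ is small whenever $\sigma\in U$ and $\log|w|\in A$. Put $r=\rho/a$ and
$$
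\Psi^*=\phi_r\circ\Psi\circ e^{-r\cL},
$$
where the flow is taken along the segment $[0,r]$. The trajectories exist for $\ve=0$, and hence for $|\ve|<\ve_0$ by compactness. So $\Psi^*$ is a holomorphic map to $\mathcal X$. It equals $\Psi$ for small $z$, and $F\circ\Psi^*$ is meromorphic.

\emph{Step 2.} Write $\tau_\theta(\sigma,v,t)=(\sigma',v',t)$. As $z\to\infty$ in \eqref{liou}, $p$ tends to $\sigma-a\theta=s_\theta\sigma'$, where no $\ell$ vanishes. Moreover $s_\theta u/v'$ tends to $1$, because $s_\theta\kappa_\theta(s_\theta\sigma')=\kappa_{-\theta}(\sigma')$. So for large $z$ we can write
$$
s_\theta\Psi^*=(\sigma'+P^*,\,v'e^{Y^*}),\qquad Z^*=(P^*,Y^*)=\sum_{j\ge0}\ve^jZ_j^*(w),
$$
and $Z^*$ solves \eqref{conj} for $(\sigma',v',t)$. The function $Z_0^*$ is holomorphic in $1/z$ and vanishes at $z=\infty$. As $A$ is arbitrary, all the $Z_j^*$ are holomorphic on one set $\{w\in T:|z|>z_0\}$.

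Now $tv'^{\,-\theta}$ is a multiple of $1/z$. The other $tv'^{\,\beta}$ are divisible by $\ve$, since their order in $\ve$ is $k-(s_\theta\beta,\xi)$. The formal series can therefore be rearranged as $Z(\sigma',v',t)=\sum\ve^jZ_j'$. Each $Z_j'$ is a finite sum of monomials $w^\lambda$ times formal power series in $1/z$.

Let $\sigma$ be irrational. We show by induction that $Z_j^*=Z_j'$. For $j=0$ this is formal uniqueness. For $j\ge1$, both satisfy the same linear equation
$$
\bigl(\cL+j/k-J(1/z)\bigr)Z_j=h_j.
$$
Here $J$ is holomorphic near $0$, $J(0)$ is nilpotent, and $h_j$ is built from the earlier terms. Split the Laurent series of $Z_j^*$ according to the cosets of $\Z\theta$ in $Q$. Each part has the form $w^\lambda\varphi(z)$, where $\varphi$ is single-valued. It solves a linear ordinary differential equation with a regular singularity at $z=\infty$, whose right-hand side is meromorphic there by induction. So $\varphi$ is meromorphic at $\infty$.

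Each part of $Z_j^*-Z_j'$ is thus a formal Laurent solution of the homogeneous equation. A leading monomial $w^\lambda$ would satisfy $(\lambda,\sigma+\xi/k)+j/k=0$. This is impossible, so $Z_j^*=Z_j'$.

Hence the formal series $Z(\sigma',v',t)$ is the Laurent series of $Z^*$, which is holomorphic in $\sigma\in U$. Cauchy's inequalities give $U+\theta\subset\cD$. We apply this to a slightly larger polydisc, and take $A$ large and $\ve_0$ small. Then $s_\theta\Psi^*=\Psi\circ\tau_\theta$ for large $z$. Since $F$ is $W$-invariant, $F\circ\Psi^*$ is the required function.
\end{proof}

Thus $V'\cap\cD$ is stable under $Q$, and Lemma \ref{conv} gives $V'\subset\cD$.

\begin{Proposition}\label{tube}
Let $U$ be a polydisc with closure in $V'$. For some $\epsilon>0$, $F\circ\Psi$ extends meromorphically to $U\times T\times\{|t|<\epsilon\}$. These extensions satisfy $F\circ\Psi=F\circ\Psi\circ\tau_\theta$ for small $t\neq0$.
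\end{Proposition}

\begin{proof}
Consider the convex open sets $C$ which contain the base of \eqref{cone} and such that $F\circ\Psi$ extends to $U\times D(C)$. Intersections of convex sets are connected, so these extensions agree. By $(E1)$ there is a largest such set $\mathcal C$.

Let $\tau$ be a composite of maps \eqref{tau}. It has the form $(\sigma+\nu,\varkappa(\sigma)t^{[\nu]}v,t)$, where $\varkappa(U)$ is relatively compact in $T$. We claim that $D(\mathcal C)$ contains a region
\begin{equation}\label{cone2}
|t^{1+(\beta,\nu)}v^\beta|<\epsilon_\tau\qquad(\beta\in S)
\end{equation}
on which the extension is $F\circ\Psi\circ\tau$.

Assume this for $\tau$, and apply Proposition \ref{neck} to $U+\nu$ with $A$ large. By the identity theorem, the function obtained there depends only on $(\sigma,v,t)$ for $\ve\ne0$. Pull it back by $\tau$. We get a meromorphic function on some $U\times D(C)$ with $C$ convex. It agrees with $F\circ\Psi\circ\tau$ on an open part of \eqref{cone2}, and with $F\circ\Psi\circ\tau_\theta\tau$ on an open part of the corresponding region for $\tau_\theta\tau$. Gluing twice and using $(E1)$ proves the claim for $\tau_\theta\tau$.

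The base of \eqref{cone2} contains a ray with direction $(\nu,-1)$, and every $\nu\in Q$ occurs. The recession cone of the open convex set $\mathcal C$ is closed and convex, so it contains $V_\R\times(-\infty,0]$. Hence $\mathcal C\supset V_\R\times(-\infty,\log\epsilon)$ for some $\epsilon$. Near $t=0$ the series converges for every $v$, so the proposition follows.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}

Let $e^{-\psi}$ be the radius of $F\circ\Psi$ in $t$. By $(E2)$, $\psi$ is plurisubharmonic on $\cD\times T$. For $\sigma\in V'$ it is bounded above in $v\in T$ by Proposition \ref{tube}, so it does not depend on $v$. The same is true for all $\sigma\in\cD$, since plurisubharmonic functions which agree almost everywhere are equal.

The invariance under $W$ and $\tau_{\pm\theta}$ shows that $\psi(\sigma)$ is invariant under $W\ltimes Q$. So $\psi$ extends to an invariant plurisubharmonic function on $\cD+Q$. In particular it is defined on the complement of the walls. We now estimate it near the walls and at infinity.

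\begin{Lemma}\label{wall}
The function $\psi$ is bounded above near every real point $\sigma_*$ which lies on exactly one wall.
\end{Lemma}

\begin{proof}
It suffices to bound $\psi$ almost everywhere. After a translation, $\sigma_*\in\overline\Pi$. There are two cases.

\emph{Case 1: $(\gamma,\sigma_*)=0$ and $\sigma_*\in\Pi$.} With $g,\eta$ as in Section 3, use the canonical coordinates $(q^\perp,\eta/g;\,p^\perp,g^2/2)$. For fixed $\eta/g$, the function $M$ is even in $g$ and has at most a simple pole at $g=0$. So $M$ is holomorphic in these coordinates, and so is $F$. The flow of $\frac12(p,p)$ for time $r$ adds $rp^\perp$ to $q^\perp$ and $r/(\gamma,\gamma)$ to $\eta/g$.

Consider its backward orbits with $p=\sigma$ near $\sigma_*$, starting with $(q^\perp,\eta/g)$ in the unit ball. On a neighbourhood of fixed size of these orbits we have $e^rM=O(e^{cr})$ for $r\le0$, with some $c>0$. Indeed, this holds on a small fixed circle $|g|=\mathrm{const}$ because $\sigma_*\in\Pi$, and inside the circle by the maximum principle. Cauchy's inequalities give the same bound for the derivatives.

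Lemma \ref{ode} now gives a solution of \eqref{sys} exponentially asymptotic to each of these orbits. It is holomorphic in the data for $|t|<\epsilon$, where $\epsilon$ does not depend on $\sigma$. For $(\gamma,\sigma)\ne0$ and small $t$, it is $\Psi$ by Lemma \ref{conv}(ii). Hence $\psi(\sigma)\le-\log\epsilon$.

\emph{Case 2: $(\theta,\sigma_*)=-1$ with $\theta\in S$.} Here $1+(\beta,\sigma_*)>0$ for $\beta\ne\theta$. The reflection $\sigma\mapsto\sigma-a\theta$ preserves $\psi$ and changes the sign of $a$. So we may take $\sigma\in V'$ near $\sigma_*$ with $\Re a>0$.

We use \eqref{scale} and compare \eqref{sys} with \eqref{liou}. Let $L$ be a large constant. Choose $w$ so that $z=1-L|a|$ and so that the rescaled $\tilde u$ in \eqref{liou} lies in a compact subset of $T$ depending only on $L$. This is possible because $|t\tilde u^\theta|=z/L^2$. For $r\le0$ we have
$$
L|a|\le|1-ze^{ar}|\le(L+|r|)\,|a|.
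$$
Along the backward orbit, \eqref{liou} therefore satisfies
$$
|p-\sigma|\le2/L,\qquad |t\tilde u^\theta|\le L^{-2},\qquad |t|,\ |t\tilde u^\beta|\le C_L|\ve|e^{cr}\quad(\beta\ne\theta),
$$
where $c>0$ and $C_L$ do not depend on $\sigma$. Such bounds also hold near the chosen point $(\sigma,w)$.

By \eqref{split}, the deviation from \eqref{liou} in the chart (I) obeys an equation with $\mathcal F(r,0)=O(\ve e^{cr})$. Its Lipschitz constant is $\delta+O(L^{-2}\delta^{-1})+O(\ve)$. Choose $\delta$, then $L$, then $\ve_1$, all independent of $\sigma$. Lemma \ref{ode} gives a solution of \eqref{sys} which is holomorphic for $|\ve|<\ve_1$. As $\Re a>0$, Lemma \ref{conv}(ii) identifies it with $\Psi$ for $r\ll0$.

Continuing in $r$ up to $0$, we see that $F\circ\Psi(\sigma,\ve^{[-\xi]}w,\ve^k)$ has radius at least $\ve_1$ in $\ve$ at the chosen point. By Propositions \ref{neck} and \ref{tube}, this radius is bounded below uniformly in $w\in T$. By $(E2)$ it is then independent of $w$. Hence $\psi(\sigma)\le-k\log\ve_1$.
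\end{proof}

Fix $\lambda\in Q$ which is orthogonal to no root and to no nonzero sum of two long roots.

\begin{Lemma}\label{infty}
Let $\sigma_0\in\Pi$. Then $\psi(\sigma_0+s\lambda)\to-\infty$ as $|\Im s|\to\infty$, uniformly for $0\le\Re s\le1$.
\end{Lemma}

\begin{proof}
Put $h=1/s$ and $p=\lambda/h+\pi$. Let $y$ denote the collection consisting of $t$ and the $tu^\beta$. Call a function of $(\pi,y,h)$ \emph{admissible} if it vanishes at $y=0$ and is holomorphic on any given bounded set of $(\pi,y)$ once $h$ is small.

By \eqref{deg} and $(A2)$, we have $c_\beta=h^{-1}c_\beta^0+c_\beta^1(\pi)+O(h)$, where $c_\beta^0$ is constant and $c_\beta^1$ is affine. Up to functions of $t$ alone,
$$
H=\frac{(\lambda,\pi)}h+\frac12(\pi,\pi)+\frac1h\sum_\beta c_\beta^0\,tu^\beta+(\text{admissible}).
$$
We apply three canonical transformations, with generating functions $(\pi,q)+\chi_i$. The first has $\chi_1=-\sum_\beta c_\beta^0\,tu^\beta/(\lambda,\beta)$. It brings $H$ to the form
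$$
\frac12(p,p)+\sum_\nu g_\nu(\pi,t)u^\nu+h\cdot(\text{admissible}).
$$
Here $\nu$ runs over the sums of at most two long roots, every $g_\nu u^\nu$ is admissible, and $g_0=t\,l(\pi)+\mathrm{const}\cdot t^2$ with $l$ affine. The second has $\chi_2=-h\sum_{\nu\ne0}g_\nu u^\nu/(\lambda,\nu)$, and the third has $\chi_3=-t\,l(\pi)$. Each of the three changes $p$ and $q$ by admissible functions. The result is $\frac12(p,p)+hH_1$ with $H_1$ admissible.

Take $\omega=\pm ih/|h|$ with $\Re\omega>0$. Then $\Re\omega\to1$, and for $\sigma=\sigma_0+s\lambda$,
$$
\Re\bigl(\omega(1+(\beta,\sigma))\bigr)=(1+(\beta,\sigma_0))\Re\omega.
$$
So the constant $c$ in the proof of Lemma \ref{conv} can be chosen independently of $h$. Given $R>0$, that proof applies to $\frac12(p,p)+hH_1$ on the set $|t|<R$, $|v^\beta|<2$, once $h$ is small.

Transforming back, we get a holomorphic solution of \eqref{conj} on this set, for all exponents near $\sigma$. It vanishes at $t=0$, so it is $Z$ by formal uniqueness. Hence $\psi(\sigma)\le-\log R$.
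\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
For $\sigma_0$ in a dense open subset of $\Pi$, the real line $\sigma_0+\R\lambda$ meets the walls one at a time. For $s\notin\R$, the point $\sigma_0+s\lambda$ lies on no wall. So $\psi(\sigma_0+s\lambda)$ is subharmonic on $\C/\Z$ outside a finite set. It extends across this set by Lemma \ref{wall}, and it tends to $-\infty$ at both ends by Lemma \ref{infty}. By the maximum principle it is identically $-\infty$.

Thus $\psi=-\infty$ on a nonempty open subset of $V_\R$. Such a set is not pluripolar, and $V'$ is connected. Hence $\psi\equiv-\infty$ on $V'$. The invariance under \eqref{tau} follows from Proposition \ref{tube} by analytic continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $f(p_0,u_0,t_0;r)$ be the value of $F$, at time $t_0e^r$, on the solution through $(p_0,u_0)$ at time $t_0$. It is holomorphic near $r=0$ over the connected manifold $\Vr\times T\times\C^*$.

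First let the masses be nonzero. For small $t_0$, the map $(\sigma,v)\mapsto\Psi(\sigma,v,t_0)$ is close to the identity on a ball in $V'\times T$. So on a nonempty open set of initial data,
$$
f=F\circ\Psi\bigl(e^{r\cL}(\sigma,v,t_0)\bigr).
$$
By Theorem \ref{th2}, the radius of $f$ in $r$ is infinite on this open set. By $(E2)$ it is infinite everywhere. Since $f$ is holomorphic near $r=0$, its restriction to every $r$-line is a meromorphic function on $\C$.

Finally, regard the masses as further variables. By $(E3)$, the radius of $f$ is infinite where they are all nonzero. By $(E2)$, it is infinite for all masses.
\end{proof}

\end{document}
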